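\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\loc}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Lip}{\mathrm{Lip}_0}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal local uniqueness for the vacant set of\\ random interlacements}
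\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The vacant set of random interlacements on $\Z^d$, $d\ge3$, has a unique infinite cluster when the level $u$ is below a critical value $u_*$. Drewitz, R\'ath and Sapozhnikov showed for small $u$ that this cluster is also locally unique, in the sense that it absorbs all vacant connected sets of large diameter. Goswami, Rodriguez and Shulzhenko extended this to all $u<u_*$.

For all $d\ge3$ and $0<u<u_*$, we prove local uniqueness in terms of capacity and volume, with optimal rates. The probability that the infinite cluster misses a finite set is exponential in the capacity of that set. The capacity of a finite cluster has an exponential tail, with exact rate $(\sqrt{u_*}-\sqrt u)^2$ if $d=3$. A finite cluster has at least $n$ vertices with probability $\exp\{-(I(u)+o(1))n^{(d-2)/d}\}$, where $I(u)$ is given by a variational formula, and the volume above which uniqueness holds in a box of radius $n$ is asymptotic to $(d\log n/I(u))^{d/(d-2)}$. As a consequence of the capacity bound, the percolation function is analytic on $[0,u_*)$.
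\end{abstract}

\section{Introduction}

Sznitman's random interlacements \cite{Sz10} are a Poisson cloud of doubly infinite random walk trajectories in $\Z^d$, $d\ge3$, with an intensity parameter $u\ge0$. The vertices that no trajectory visits form the vacant set $\V^u$, whose law is determined by
\[
\P[K\subseteq\V^u]=e^{-u\,\capa(K)},\qquad K\subset\Z^d\text{ finite}.
\]
There is $u_*\in(0,\infty)$ such that all connected components (clusters) of $\V^u$ are finite for $u>u_*$, while for $u<u_*$ there is exactly one infinite cluster $\cC^u_\infty$; see \cite{Sz10,SS,Te09a}. We write $\cC^u(0)$ for the cluster of the origin, and
\[
\theta(u)=\P[|\cC^u(0)|=\infty],\qquad b=b(u)=\sqrt{u_*}-\sqrt u .
\]

This paper asks how large a vacant connected set can be without being locally attached to the infinite cluster. Call two connected subsets of $\V^u\cap B(0,n)$ \emph{separated} if they lie in different components of $\V^u\cap B(0,2n)$. Let $\mathrm{Diam}_n$ be the maximum, over separated pairs, of the smaller of the two diameters (zero if there is no such pair). Define $\mathrm{Cap}_n$ and $\mathrm{Vol}_n$ in the same way from capacities and cardinalities. The main theorem of Drewitz, R\'ath and Sapozhnikov \cite{DRS}, which followed the work of Teixeira \cite{Te11} for $d\ge5$, says that for small $u$,
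\begin{equation}\label{eq:DRS}
\P[B(0,n)\cap\cC^u_\infty=\emptyset]\le Ce^{-n^c}
\qquad\text{and}\qquad
\P[\mathrm{Diam}_n\ge n/10]\le Ce^{-n^c}.
\end{equation}

These bounds are now known for all $u<u_*$. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} proved a version with sprinkling, and Goswami, Rodriguez and Shulzhenko \cite{GRS1} removed the sprinkling. In \cite{GRS1,GRS2} it is also shown that the exponential cost of a finite cluster joining two vertices at Euclidean distance $n$ is of order
\[
\sigma(n)=\frac{\pi n}{3\log n}\quad(d=3),\qquad\qquad \sigma(n)=n\quad(d\ge4),
\]
and is asymptotic to $b^2\sigma(n)$ if $d=3$. Bounds in terms of distance are sharp only for thin clusters. For a finite cluster with $n$ vertices they give $\exp\{-c\,\sigma(n^{1/d})\}$, which is not the right order in any dimension. Our first result holds for all shapes.

\begin{theorem}[Local uniqueness in capacity]\label{thm:cap}
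Let $d\ge3$ and $0<u<u_*$. There exist $a,c>0$ and $C<\infty$ such that for all finite $K\subset\Z^d$, $t>0$ and $n\ge2$,
\begin{gather}
e^{-C\,\capa(K)}\le\P[K\cap\cC^u_\infty=\emptyset]\le e^{-c\,\capa(K)},\label{eq:K}\\
\P[\cC^u(0)\text{ is finite and }\capa(\cC^u(0))\ge t]\le Ce^{-at},\label{eq:tail}\\
\P[\mathrm{Cap}_n\ge t]\le Cn^d\,e^{-a\min\{t,\sigma(n)\}}.\label{eq:LU}
\end{gather}
If $d=3$, then $a$ can be any number in $(0,b^2)$, with $C$ depending on $a$.
\end{theorem}

The exponential order in \eqref{eq:tail} and \eqref{eq:LU} is optimal, and so is the constant $b^2$ for $d=3$; see Section~\ref{sec:optimal}. For $d\ge4$ we do not identify the best $a$.

For the volume we find the exact constants in every dimension. Put $\Theta(s)=\theta(\max\{s,0\}^2)$, and define a non-decreasing function $\eta:\R\to[0,1]$ by
\[
\eta(s)=\Theta(\sqrt{u_*}+b-s)\quad\text{for }s>b,\qquad\eta(s)=0\quad\text{for }s\le b.
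\]
Let $\Lip$ be the set of Lipschitz functions on $\R^d$ that tend to $0$ at infinity, and let $\cD(F)=\frac1{2d}\int|\nabla F|_2^2$. Set
\begin{align*}
I(u)&=\inf\Big\{\cD(F):F\in\Lip,\ \int_{\R^d}\eta(F)\ge1\Big\},\\
\gamma_d&=\inf\big\{\cD(F):F\in\Lip,\ F\ge1\text{ on }[-1,1]^d\big\}.
\end{align*}
Both numbers are finite, and they are positive by the Sobolev inequality.

\begin{theorem}[Exact constants]\label{thm:vol}
Let $d\ge3$ and $0<u<u_*$. As $n\to\infty$,
\begin{align}
n^{2-d}\log\P[B(0,n)\cap\cC^u_\infty=\emptyset]&\longrightarrow-\gamma_d\,b^2,\label{eq:ball}\\
n^{-\frac{d-2}d}\log\P[n\le|\cC^u(0)|<\infty]&\longrightarrow-I(u),\label{eq:vol}\\
(\log n)^{-\frac d{d-2}}\,\mathrm{Vol}_n&\longrightarrow\big(d/I(u)\big)^{\frac d{d-2}}\quad\text{in probability}.\label{eq:threshold}
\end{align}
\end{theorem}

The formula for $I(u)$ has the following meaning. The square root of the local intensity must rise from $\sqrt u$ at infinity to $\sqrt{u_*}$ on a surface that encloses the cluster. Inside that surface it must fall again, for the cluster to have positive density. The function $F$ records the rise and the fall with the same sign.

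Theorem~\ref{thm:cap} also settles the regularity of $\theta$ below $u_*$. It was known to be $C^1$ there, by \cite{Sz21} and \cite{GRS1}.

\begin{corollary}\label{cor:analytic}
For $d\ge3$, the function $\theta$ extends analytically to a complex neighborhood of $[0,u_*)$.
\end{corollary}

Let us compare these results with earlier work. For level sets of the Gaussian free field, Panagiotis and Severo \cite{PS} proved the analogues of \eqref{eq:tail}, with an unspecified rate, and of Corollary~\ref{cor:analytic}. They left open the optimal constants for capacity and volume, and suggested random interlacements as a further case. Two of their ideas are used below: refining a coarse graining only where it fails for local reasons, and deducing analyticity from the capacity tail. The lower bound in \eqref{eq:ball} follows from \cite{LS} and \cite{DGRST}. The same constant is known for disconnection from the boundary of a proportionally larger box \cite{Sz17,NS,DGRST}, so the only addition in \eqref{eq:ball} is the upper bound for disconnection from infinity. The results closest to \eqref{eq:vol} are those of Sznitman on macroscopic holes \cite{Sz19} and on an excess of disconnected points \cite{Sz23}. They concern monotone events inside a box of fixed macroscopic size, and the event in \eqref{eq:vol} has neither feature. Our proofs take the stretched exponential bounds of \cite{DGRST,GRS1} as input (Theorem~\ref{thm:input}).

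\medskip

We now outline the proofs. Attach to each vertex and each scale a local intensity, namely an average of the local times. If local existence or uniqueness fails there, then either the local intensity is nearly critical or higher (the vertex is \emph{hot}), or the configuration is atypical for its own local intensity (the vertex is \emph{bad}). A dichotomy of this kind goes back to \cite{Sz17}. We deduce from the conditional independence lemma of \cite{DRS} that an event which is unlikely at every level stays unlikely given the distant configuration, even if it is not monotone. Bad vertices can therefore be treated by a Peierls argument.

For Theorem~\ref{thm:cap}, we run this argument on a graph whose vertices are boxes of all scales. It produces a set that surrounds the cluster and consists of hot vertices and a controlled number of bad boxes of bounded size. The hot vertices cost almost $b^2$ per unit of capacity. If $d=3$, the bad boxes carry a negligible part of the capacity.

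For Theorem~\ref{thm:vol}, we combine the isomorphism theorem with Gaussian isoperimetry. Up to probability about $e^{-t}$, the square root of the local intensity follows a function of Dirichlet energy at most $t$. We reflect this function across the boundary of the cluster. The reflection creates jumps only on a very small set, and a mollification removes them. The lower bounds use the tilted interlacements of \cite{LS}; a tilt that first rises and then falls appears in \cite{GRS2}.

\medskip

Section~\ref{sec:notation} contains notation and known results. Section~\ref{sec:dec} proves two decoupling estimates, and Section~\ref{sec:cg} sets up the coarse graining. The two theorems are proved in Sections~\ref{sec:cap} and~\ref{sec:vol}. Section~\ref{sec:further} treats analyticity and optimality. Two lemmas of potential theory are proved in the Appendix.

\section{Notation and preliminaries}\label{sec:notation}

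\subsection{Basic notation}

We write $|x|$ for the sup-norm and $|x|_2$ for the Euclidean norm. Distances, diameters and the balls $B(x,r)\subset\Z^d$ refer to the sup-norm. Paths are nearest-neighbor paths, and $\partial K$ is the set of vertices of $K$ with a neighbor outside $K$. We put $\langle\mu,f\rangle=\sum_x\mu(x)f(x)$. Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $d$ and on parameters that have been fixed, but never on scales or sets.

\subsection{Simple random walk and potential theory}

Let $P_x$ be the law of simple random walk $(X_k)$ started at $x$. Let $H_K$ and $\widetilde H_K$ be its first visits to $K$ at a time $k\ge0$ and $k\ge1$, respectively. We write $g$ for the Green function, $g_U$ for the Green function of the walk killed on leaving $U$, and $G\mu=\sum_yg(\cdot,y)\mu(y)$. For finite $K$, let
\[
e_K(x)=P_x[\widetilde H_K=\infty]\,1_K(x),\qquad\capa(K)=\sum_xe_K(x),\qquad h_K(x)=P_x[H_K<\infty]=Ge_K(x).
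\]
The Dirichlet energy is $\cE(f)=\frac1{2d}\sum_{\{x,y\}}(f(x)-f(y))^2$, where the sum runs over edges. The following facts are standard; see \cite{La}. As $|x-y|\to\infty$,
\begin{equation}\label{eq:green}
g(x,y)\sim c_d|x-y|_2^{2-d},\qquad c_3=\tfrac3{2\pi}.
\end{equation}
One has $\cE(G\mu)=\langle\mu,G\mu\rangle$ and $\langle e_K,h_{K'}\rangle=\langle e_{K'},h_K\rangle$. Capacity is subadditive, and $\capa(K)\le\capa(K')$ whenever every path from $K$ to infinity meets $K'$.

For integers $\kappa\ge4d$ and $L\ge1$, let $D_L=\{y\in\Z^d:|y|_2\le\kappa L\}$, and let $\mu_{x,L}$ be the uniform probability measure on $x+D_L$. The next two lemmas are proved in the Appendix. The second is a variant, for balls of different sizes, of an extraction theorem of Asselah and Schapira \cite{AS}.

\begin{lemma}\label{l:pot}
(a) If $K$ contains $x_1,\dots,x_m$ with $|x_i-x_j|\ge|i-j|$, $m\ge2$, then $\capa(K)\ge c\,\sigma(m)$. If $d=3$, then $\capa(K)\ge(1-o(1))\sigma(m)$ as $m\to\infty$.

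(b) If $d=3$, then $\max_xe_S(x)\to0$ as $\diam(S)\to\infty$, uniformly over finite connected sets $S$.

(c) Let $\eps>0$. If $\kappa$ is large enough, then $G\mu_{x,L}\le(1+\eps)\,g(y,\cdot)$ for all $L\ge1$ and $y\in B(x,L)$.
\end{lemma}

\begin{lemma}\label{l:extract}
For $\delta\in(0,1)$ there is $c_\delta>0$ with the following property. Every finite family of balls $B(x_i,r_i)$, $i\in J$, with integer radii $r_i\ge0$, has a subfamily $J'$ whose union $A$ satisfies
\[
\capa(A)\ge(1-\delta)\,\capa(\{x_i:i\in J\})\qquad\text{and}\qquad\capa(A)\ge c_\delta\sum_{i\in J'}(r_i+1)^{d-2}.
\]
\end{lemma}

\subsection{Local times and tilted interlacements}

Let $\loc^u_x$ be the total number of visits to $x$ by the trajectories at level $u$, so that $\V^u=\{x:\loc^u_x=0\}$. For finite $K$, keep from each trajectory that hits $K$ the piece between its first and last visit to $K$. These pieces form a Poisson process with intensity $u\,Q_K$, where
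\begin{equation}\label{eq:Q}
Q_K(y_0,\dots,y_k)=e_K(y_0)\,(2d)^{-k}\,e_K(y_k).
\end{equation}
The total mass of $Q_K$ is $\capa(K)$; see \cite{Sz10}.

Let $f:\Z^d\to(0,\infty)$ be equal to $1$ outside a finite set, and let $\bar f(x)$ be the mean of $f$ over the neighbors of $x$. Following \cite{LS}, define
\[
Z_f=\prod_x\big(f(x)/\bar f(x)\big)^{\loc^u_x},\qquad\P^f=Z_f\cdot\P .
\]
If $K$ is a large box, multiplying \eqref{eq:Q} by $\prod_if(y_i)/\bar f(y_i)$ replaces the step probabilities $\frac1{2d}$ by $f(y_{i+1})/(2d\bar f(y_i))$, and preserves the total mass. Thus $\P^f$ is a probability measure, under which the trajectories at level $u$ are the interlacements of $\Z^d$ with conductances $f(x)f(y)/2d$. In particular,
\begin{equation}\label{eq:mean}
\E^f[\loc^u_x]=u\,f(x)\bar f(x).
\end{equation}
Let $E^f_x$ denote expectation for the walk with these conductances. By the Gaussian bounds of \cite{De}, its Green function is at most $Cg$, with $C$ depending only on $d$ and $\max f/\min f$. The next lemma includes the untilted case $f\equiv1$.

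\begin{lemma}\label{l:conc}
Let $\mu\ge0$ have finite support. Put $T=\langle\mu,\loc^u\rangle$ and $m=\E^f[T]$, and suppose $E^f_x[\sum_k\mu(X_k)]\le\beta$ for all $x$. For $0\le\lambda<1/\beta$ and $r\ge0$,
\[
\E^f[e^{\lambda T}]\le e^{\lambda m/(1-\lambda\beta)},\quad
\P^f[\sqrt T\ge\sqrt m+r]\le e^{-r^2/\beta},\quad
\P^f[\sqrt T\le\sqrt m-r]\le e^{-r^2/(4\beta)}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:conc}]
We may assume $m>0$. The variable $T$ is the sum of $\xi=\sum_k\mu(X_k)$ over a Poisson process of walks, started at their entrance in the support of $\mu$. Let $\nu$ be its intensity. Ordering the times in $\xi^j$ and using the Markov property gives $\int\xi^j\,d\nu\le j!\,\beta^{j-1}m$. Since $\log\E^f[e^{\lambda T}]=\int(e^{\lambda\xi}-1)\,d\nu$, the first bound follows, and also $\E^f[e^{-\lambda T}]\le e^{-\lambda m+\lambda^2\beta m}$ for all $\lambda\ge0$. Apply Markov's inequality with $\lambda\beta=r/(\sqrt m+r)$ for the upper tail, and with $\lambda\beta=r/(2\sqrt m)$ for the lower tail.
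\end{proof}

\subsection{Known percolation estimates}

Besides the FKG inequality for $\V^u$ \cite{Te09b}, we use the following.

\begin{theorem}[{\cite[Theorem 1.2]{DGRST}, \cite[Theorem 1.1]{GRS1}}]\label{thm:input}
(a) For $u'<u_*$ there are $c,C$ such that for all $v\le u'$ and $L\ge1$, with probability at least $1-Ce^{-L^c}$, the set $\V^v\cap B(0,L)$ has a component of diameter at least $L/5$, and any two of its components of diameter at least $L/10$ are connected in $\V^v\cap B(0,2L)$.

(b) For $v\ne u_*$ there are $c,C$ such that $\P[L\le\diam(\cC^v(0))<\infty]\le Ce^{-L^c}$ for all $L\ge1$.
\end{theorem}

\section{Decoupling of non-monotone events}\label{sec:dec}

This section contains two estimates with multiplicative errors, valid for arbitrary local events. The first is used throughout, and the second only for \eqref{eq:threshold}. A conditional decoupling with sprinkling was proved in \cite{AP}, and \cite{GRS1} handles non-monotone events by imposing them on many families of excursions at once. Here we allow a polynomial separation of scales, which makes a direct comparison of densities possible.

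\subsection{Conditioning on the distant configuration}

\begin{lemma}\label{l:dec}
Let $r\ge1$, $M\ge C(d)$ and $R\ge M^2r$ be integers, and let $\emptyset\ne D\subseteq B(0,r)$. Let $\mathcal A$ be a set of functions $\ell:D\to\N$ with $\sum_y\ell(y)\le M$. For every $u\ge0$, almost surely,
\[
\P\big[\loc^u|_D\in\mathcal A\ \big|\ \loc^u_y,\ y\notin B(0,R)\big]\le C(d)\sqrt M\,\sup_{v\ge0}\P[\loc^v|_D\in\mathcal A].
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:dec}]
Let $U=B(0,R)$, and give a path with $k$ steps the weight $(2d)^{-k}$. Condition on the parts of the trajectories outside $U$ and on the endpoints of their excursions in $U$. By \cite[Lemma 4.4]{DRS}, these excursions are then independent, and each is a path in $U$ between its prescribed endpoints $x,x'\in\partial U$, chosen with probability proportional to its weight.

For $y\in D$, let $w(y,x)$ be the total weight of the paths in $U$ from $y$ to $x$ that do not return to $D$. With $T=H_{\partial B(0,Mr)}$,
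\[
w(y,x)=E_y\big[g_{U\setminus D}(X_T,x);\ T<\widetilde H_D\big].
\]
The function $g_U(\cdot,x)$ is positive and harmonic in $B(0,R-1)$. By the Harnack inequality and the gradient estimate \cite[Section 1.7]{La}, it equals $g_U(0,x)(1+O(1/M))$ on $B(0,Mr)$. Moreover, $h_D\le C/M$ on $\partial B(0,Mr)$ and beyond. For $z\in\partial B(0,Mr)$ this gives
\[
g_{U\setminus D}(z,x)=g_U(z,x)-E_z[g_U(X_{H_D},x);\,H_D<H_{U^c}]=g_U(0,x)(1+O(1/M)),
\]
and it also gives $P_y[T<\widetilde H_D]=e_D(y)(1+O(1/M))$. Hence
\begin{equation}\label{eq:w}
w(y,x)=g_U(0,x)\,e_D(y)\,(1+O(1/M)).
\end{equation}

Condition further on which excursions hit $D$, and let $l$ be their number. They remain independent. For each of them, the piece $\gamma=(y_0,\dots,y_k)$ between the first and last visit to $D$ has law proportional to $w(y_0,x)(2d)^{-k}w(y_k,x')1_{\{\gamma\subseteq U\}}$. Let $\bar Q=Q_D/\capa(D)$. Since $\bar Q[\gamma\not\subseteq U]\le C/M$, \eqref{eq:w} shows that this law is at most $(1+C/M)\bar Q$.

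The event $\{\loc^u|_D\in\mathcal A\}$ is impossible if $l>M$. Otherwise its conditional probability is at most $(1+C/M)^Mp_l$, where $p_l$ is the probability that $l$ independent paths with law $\bar Q$ produce local times in $\mathcal A$. At level $v=l/\capa(D)$, exactly $l$ trajectories hit $D$ with probability $e^{-l}l^l/l!\ge c/\sqrt M$. Thus $p_l\le C\sqrt M\,\P[\loc^v|_D\in\mathcal A]$.
\end{proof}

\subsection{Two distant boxes}

\begin{lemma}\label{l:two}
Fix $u>0$. Let $K_1,K_2$ be translates of $B(0,r)$ at distance $\Delta$. Let $E_i$ be an event determined by $\loc^u|_{K_i}$ on which $\sum_{y\in K_i}\loc^u_y\le M$. If $\Delta\to\infty$ and $1\le r,M\le\Delta^{o(1)}$, then $\P[E_1\cap E_2]\le(1+o(1))\,\P[E_1]\,\P[E_2]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:two}]
Write $e=e_{K_i}$ on $K_i$. The trace of a trajectory on $K_i$ is the sequence of its successive positions in $K_i$. The traces form a Poisson process with intensity $u\nu_i$, where
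\[
\nu_i(y_0,\dots,y_l)=e(y_0)\,q_i(y_0,y_1)\cdots q_i(y_{l-1},y_l)\,e(y_l),
\]
and $q_i(y,y')$ is the probability that the walk from $y$ first returns to $K_i$ at $y'$. From distance $\rho\ge Cr$, the walk enters $K_i$ at $y'$ with probability comparable to $\rho^{2-d}e(y')$; see \cite[Sections 2.1--2.2]{La}. Decomposing at the first time the walk is at distance $Cr$, we get $q_i(y,y')\ge cr^{2-d}e(y)e(y')$. In the same way, a direct passage from $y$ in one box to $y'$ in the other has probability at most $C\Delta^{2-d}e(y)e(y')$.

Let $u\nu_{12}$ be the intensity of the pairs of traces of trajectories that hit both boxes. Two traces of length at most $M$ can be interleaved with $k$ passages in at most $2(2M)^{k-1}$ ways, each of which cuts the traces at $k-1$ places. On such pairs, therefore,
\[
\nu_{12}\le\zeta\,\nu_1\otimes\nu_2,\qquad\zeta=\sum_{k\ge1}(C\Delta^{2-d})^k(CMr^{d-2})^{k-1}\le C/\Delta .
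\]
Let $m_i(l)$ be the $\nu_i^{\otimes l}$-measure of the $l$-tuples of traces that realize $E_i$. It vanishes for $l>M$, and $\P[E_i]=e^{-u\capa(K_i)}\sum_lu^lm_i(l)/l!$. Splitting according to the number $k$ of trajectories that hit both boxes,
\[
\P[E_1\cap E_2]\le e^{-u\capa(K_1\cup K_2)}\sum_{l_1,l_2\le M}\ \sum_{k\le l_1\wedge l_2}\frac{\zeta^ku^{l_1+l_2-k}\,m_1(l_1)m_2(l_2)}{k!\,(l_1-k)!\,(l_2-k)!}.
\]
We have $l_i!/(l_i-k)!\le M^k$ and $\capa(K_1\cup K_2)\ge\capa(K_1)+\capa(K_2)-Cr^{2d}/\Delta$. So the right-hand side is at most $\exp\{Cr^{2d}/\Delta+M^2\zeta/u\}\,\P[E_1]\P[E_2]$.
\end{proof}

\section{Coarse graining of $\Z^d$ on all scales}\label{sec:cg}

We first define hot and bad vertices, and estimate the cost of each kind (Lemmas~\ref{l:bad} and~\ref{l:hot}). We then build from them a random set $\Sigma$. Lemma~\ref{l:moment} shows that its capacity has exponential moments, and Lemma~\ref{l:cut} shows that it separates clusters.

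\subsection{Regular, hot and bad vertices}

Fix $\kappa\ge4d$ and $\eps>0$ with $2\eps<\sqrt{u_*}<1/\eps$. For $x\in\Z^d$ and an integer $L\ge2$, let
\[
s_L(x)=\langle\mu_{x,L},\loc^u\rangle^{1/2}.
\]
Let $\vartheta_L(x)$ be the fraction of vertices of $B(x,L)$ that are connected to $\partial B(x,2L)$ in $\V^u$.

\begin{definition}\label{def:bad}
The vertex $x$ is \emph{$L$-regular} if
\begin{itemize}\itemsep0pt
\item[(R1)] some vacant path joins $B(x,L/2)$ to $\partial B(x,3L)$, and
\item[(R2)] any two vacant paths in $B(x,2L)$ from $B(x,L)$ to $\partial B(x,2L)$ are connected in $\V^u\cap B(x,4L)$.
\end{itemize}
Write $s=s_L(x)$. The vertex $x$ is \emph{$L$-hot} if $s>\sqrt{u_*}-\eps$. It is \emph{$L$-bad} if $s\le1/\eps$ and at least one of the following statements is false:
\begin{itemize}\itemsep0pt
\item[(G1)] if $s\le\sqrt{u_*}-\eps$, then $x$ is $L$-regular;
\item[(G2)] if $s\ge\sqrt{u_*}+\eps$, then $\vartheta_L(x)=0$;
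\item[(G3)] $\Theta(s+\eps)-\eps\le\vartheta_L(x)\le\Theta(s-\eps)+\eps$.
\end{itemize}
\end{definition}

These properties are functions of the local times in $x+D_L$ and do not otherwise involve $u$. A vertex that is not regular is hot or bad.

\begin{claim}\label{cl:irr}
Let $B(x,4L)\subseteq\Lambda\subseteq\Z^d$. Let $\cC$ be a component of $\V^u\cap\Lambda$ with $\diam(\cC)>4L$ and $\dist(x,\cC)\le L$. Suppose that $\dist(x,\cC)>L/2$, or that $x$ lies in another component of diameter larger than $4L$. Then $x$ is $L$-hot or $L$-bad.

Indeed, $\cC$ contains a path as in (R2). If $x$ were $L$-regular, $\cC$ would contain every such path. It would then meet $B(x,L/2)$ by (R1), and in the second case it would contain $x$.
\end{claim}

\begin{lemma}\label{l:bad}
There are $c,C$, depending only on $d,\eps,\kappa$, such that for all $u\ge0$, $x\in\Z^d$ and $L\ge C$,
\[
\P\big[x\text{ is $L$-bad}\ \big|\ \loc^u_y,\ y\notin B(x,L^{2d+2})\big]\le e^{-L^c}\quad\text{almost surely}.
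\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:bad}]
Take $x=0$, and apply Lemma~\ref{l:dec} with $D=D_L$, $r=\kappa L$ and $M=\lceil|D_L|/\eps^2\rceil$. It remains to show that $0$ is $L$-bad at level $v$ with probability at most $Ce^{-L^c}$, uniformly in $v$. Since $G\mu_{0,L}\le C/L$, Lemma~\ref{l:conc} gives $|s_L(0)-\sqrt v|\le\eps/2$ outside an event of probability $2e^{-cL}$. We assume this inequality, and so we may also assume $\sqrt v\le1/\eps+\eps$.

If (G1) fails, then $\sqrt v\le\sqrt{u_*}-\eps/2$, so Theorem~\ref{thm:input}(a) applies. Its event at scale $2L$ implies (R2). Now impose its translates to $ie_1$, $0\le i\le4L$, at the scales $L'=\lfloor L/2\rfloor$ and $2L'$. Then each $B(ie_1,L')$ contains a vacant connected set of diameter at least $L'/5$, and consecutive ones are connected. This implies (R1).

If (G2) fails, then $\sqrt v\ge\sqrt{u_*}+\eps/2$. We conclude by monotonicity and Theorem~\ref{thm:input}(b).

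For (G3), choose a finite set of levels different from $u_*$ such that $v$ lies between two of them whose square roots differ by at most $\eps/2$. As $\vartheta_L(0)$ is monotone in the level, it suffices to prove that at each fixed level $v\ne u_*$,
\begin{equation}\label{eq:density}
\P[|\vartheta_L(0)-\theta(v)|>\eps]\le Ce^{-L^c}.
\end{equation}
Let $r=\lfloor L^{1/(8d)}\rfloor$, and let $\vartheta'$ be the fraction of $y\in B(0,L)$ connected to $\partial B(y,r)$ in $\V^v$. By Theorem~\ref{thm:input}(b), $\vartheta'=\vartheta_L(0)$ outside an event of probability $Ce^{-L^c}$. The occupied part of $B(0,2L)$ is the union of $L^{d-2}$ independent copies of the occupied part at level $vL^{2-d}$. By Lemma~\ref{l:conc}, each copy has more than $L^{9/4}$ vertices with probability at most $Ce^{-cL^{1/4}}$. Replace any such copy by the empty set. The modified $\vartheta'$ has mean $\theta(v)+o(1)$, and changing one copy changes it by at most $CL^{9/4}r^dL^{-d}\le CL^{19/8-d}$. The squares of these bounds sum to at most $CL^{11/4-d}\le CL^{-1/4}$. The bounded differences inequality now gives \eqref{eq:density}.
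\end{proof}

\subsection{The cost of hot vertices}

Until the end of Section~\ref{sec:upper}, fix $u_1<u_*$ and $0<a_0<a_1<a_2<b(u_1)^2$. Choose $\eps<b(u_1)$ so small that $(b(u_1)-\eps)^2\ge(1+\eps)a_2$, and then $\kappa$ as in Lemma~\ref{l:pot}(c). All estimates will be uniform in $u\le u_1$.

\begin{lemma}\label{l:hot}
Let $\mathcal X$ be a finite deterministic set of pairs $(x,L)$. Let $\mathsf H(\mathcal X)$ be the set of $x$ that are $L$-hot for some $L$ with $(x,L)\in\mathcal X$. Then
\[
\E\big[e^{a_1\capa(\mathsf H(\mathcal X))}\big]\le\exp\Big\{\sum_{(x,L)\in\mathcal X}e^{-cL}\Big\}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:hot}]
For $\mathcal Y\subseteq\mathcal X$, let $A=A(\mathcal Y)$ be the union of the balls $B(x,L)$, $(x,L)\in\mathcal Y$. Assign to each $y\in A$ a pair $(x_y,L_y)\in\mathcal Y$ whose ball contains $y$, and put $\mu=\sum_ye_A(y)\mu_{x_y,L_y}$. This measure has mass $\capa(A)$, and $G\mu\le(1+\eps)h_A\le1+\eps$ by Lemma~\ref{l:pot}(c). If all pairs in $\mathcal Y$ are hot, then $\langle\mu,\loc^u\rangle\ge(\sqrt{u_*}-\eps)^2\capa(A)$. By Lemma~\ref{l:conc},
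\[
\P[\text{all pairs in $\mathcal Y$ are hot}]\le e^{-a_2\capa(A(\mathcal Y))}.
\]
Apply Lemma~\ref{l:extract} to the hot pairs of $\mathcal X$, with $\delta$ such that $a_1/(1-\delta)<a_2$. It gives a set $\mathcal Y$ of hot pairs with
\[
a_1\capa(\mathsf H(\mathcal X))\le a_2\capa(A(\mathcal Y))-c\sum_{(x,L)\in\mathcal Y}L .
\]
Summing over all possible $\mathcal Y$ bounds the expectation by $\prod_{(x,L)\in\mathcal X}(1+e^{-cL})$.
\end{proof}

\subsection{A separating set}

Let $L_j=2^j$ and $R_j=L_j^{2d+2}$ for $j\ge j_0$, where $j_0$ is a large constant. A \emph{block of rank $j$} is a set $Q=z+[0,R_j)^d$ with $z\in R_j\Z^d$, and we write $j(Q)=j$. It is \emph{bad} if it contains an $L_j$-bad vertex. Two blocks are adjacent if their ranks differ by at most $1$ and their distance is at most $1$. The degrees of the resulting graph are bounded in terms of $d$.

\begin{definition}\label{def:Sigma}
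Let $\cR$ be a finite deterministic set of blocks, called \emph{roots}. Let $\cB$ be the union of those connected components of bad blocks that contain a root. A block is \emph{active} if it is a root, belongs to $\cB$, or is adjacent to $\cB$. Let $\mathsf H$ be the set of vertices that, for some $j$, are $L_j$-hot and lie in an active block of rank $j$. Let $\mathsf F$ be the union of the blocks of rank $j_0$ in $\cB$. Put
\[
\Sigma=\mathsf H\cup\mathsf F,\qquad Y=a_0\,\capa(\mathsf H)+|\cB|,\qquad\|\cR\|=\sum_{Q\in\cR}2^{-j(Q)}.
\]
\end{definition}

Note that
\begin{equation}\label{eq:SigmaY}
|\mathsf F|\le R_{j_0}^d\,|\cB|\qquad\text{and}\qquad\capa(\Sigma)\le CY .
\end{equation}

\begin{lemma}\label{l:moment}
If $j_0$ is large enough, then for every $\cR$ the set $\cB$ is almost surely finite, and $\E[e^Y]\le e^{2\|\cR\|}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:moment}]
Split the blocks of rank $j$ into $3^d$ classes according to $z$ modulo $3R_j$. By Lemma~\ref{l:bad}, $k$ given blocks of one class are all bad with probability at most $(R_j^de^{-L_j^c})^k$. For a finite set $\cB_0$ of blocks, each class of each rank thus gives a bound on the probability that all of $\cB_0$ is bad. Multiply these bounds after raising them to the powers $3^{-d}j^{-2}$, whose sum is at most $1$. For large $j_0$ we obtain
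\begin{equation}\label{eq:peierls}
\P[\text{all blocks of $\cB_0$ are bad}]\le\prod_{Q\in\cB_0}\exp\{-2^{c\,j(Q)}\}.
\end{equation}
At most $C(d)^k$ connected sets of $k$ blocks contain a given block. Hence $\cB$ is almost surely finite.

On $\{\cB=\cB_0\}$ we have $\mathsf H=\mathsf H(\mathcal X_0)$ for a deterministic set $\mathcal X_0$. For large $j_0$ we have $R_j^de^{-cL_j}\le2^{-j}$, and so $\sum_{\mathcal X_0}e^{-cL}\le\|\cR\|+|\cB_0|$. By H\"older's inequality, Lemma~\ref{l:hot} and \eqref{eq:peierls},
\[
\E[e^Y;\,\cB=\cB_0]\le e^{\|\cR\|+2|\cB_0|}\,\P[\text{all blocks of $\cB_0$ are bad}]^{1-a_0/a_1}\le e^{\|\cR\|}\prod_{Q\in\cB_0}4^{-j(Q)}.
\]
The sum of the last product over connected sets containing a given root $Q$ is at most $4^{-j(Q)}\sum_{k\ge1}C(d)^k4^{-j_0(k-1)}\le2^{-j(Q)}$. Every component of $\cB_0$ contains a root, so $\E[e^Y]\le e^{\|\cR\|}\prod_{Q\in\cR}(1+2^{-j(Q)})$.
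\end{proof}

We fix such a $j_0$. The next lemma is deterministic.

\begin{lemma}\label{l:cut}
Let $\cC$ be a component of $\V^u\cap\Lambda$, and let $\pi$ be a path from a vertex $x$ to $\cC$. Then $\pi$ meets $\Sigma$ in each of the following cases.
\begin{itemize}
\item[(a)] $\Lambda=\Z^d$, $\cC$ is infinite, and $x$ lies in a root of some rank $j$ with $L_j/2<\dist(x,\cC)\le L_j$.
\item[(b)] For some $J\ge j_0$, we have $\diam(\cC)>4L_J$, and every $y\in\pi$ lies in a root of rank $J$ and satisfies $B(y,4L_J)\subseteq\Lambda$. Moreover, either $\dist(x,\cC)\ge L_J$, or $x$ lies in another component of $\V^u\cap\Lambda$ of diameter larger than $4L_J$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:cut}]
A \emph{chain} is a sequence $(y_i,k_i)$, $0\le i\le m$, with the following properties: $|y_{i+1}-y_i|\le1$, $|k_{i+1}-k_i|\le1$ and $k_i\ge j_0=k_m$; the vertex $y_0$ lies in a root of rank $k_0$; and each $y_i$ is $L_{k_i}$-hot or $L_{k_i}$-bad.

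Every chain meets $\Sigma$. To see this, suppose that no $y_i$ is in $\mathsf H$. If the block of rank $k_i$ containing $y_i$ is active, then $y_i$ is not $L_{k_i}$-hot, so it is $L_{k_i}$-bad. The block then belongs to $\cB$, and the next block is active. By induction the last block belongs to $\cB$, and so $y_m\in\mathsf F$.

It remains to find a chain on $\pi$, and for this we use Claim~\ref{cl:irr}. For $y\notin\cC$ put $k(y)=\lceil\log_2\dist(y,\cC)\rceil$. This number changes by at most $1$ along an edge. In case (a), follow $\pi$ with the pairs $(y,k(y))$ until $k(y)=j_0$. In case (b), if $\pi$ has a vertex at distance $L_J$ from $\cC$, do the same from the last such vertex. Otherwise all of $\pi$ is closer than $L_J$ to $\cC$, and $x$ lies in another large component. Then begin with $(x,J),(x,J-1),\dots,(x,\max\{k(x),j_0\})$, and if $k(x)>j_0$ continue along $\pi$ as before.
\end{proof}

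\section{Proof of Theorem~\ref{thm:cap}}\label{sec:cap}

Each upper bound follows from Lemmas~\ref{l:moment} and~\ref{l:cut} with a suitable choice of roots. The lower bound in \eqref{eq:K} comes from a comparison with a subcritical level.

\subsection{Upper bounds}\label{sec:upper}

\begin{proof}[Proof of \eqref{eq:tail}]
Let $t$ be large, and suppose that $\cC=\cC^u(0)$ is finite with $\capa(\cC)\ge t$. Then $4L_J<\diam(\cC)\le8L_J$ for some $J\ge j_0$. Take as roots the $2^d$ blocks of rank $J$ that meet $B(0,9L_J)$, and write $Y_J$ for the corresponding $Y$.

Let $S$ be the set of endpoints of paths that start in $\cC$ and avoid $\Sigma$ except possibly at their last vertex. Then $S$ is connected, $\cC\subseteq S$, and $\partial S\subseteq\Sigma$. By Lemma~\ref{l:cut}(b), $S$ lies within distance $L_J$ of $\cC$. Since $e_S$ is supported on $\partial S$, and $e_S\le e_{S\cap\mathsf H}$ on $S\cap\mathsf H$,
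\[
\capa(\cC)\le\capa(S)\le\capa(\mathsf H)+R_{j_0}^d\,|\cB|\,\max_xe_S(x).
\]
Hence $a'\capa(\cC)\le Y_J$ for a constant $a'>0$. If $d=3$ and $t$ is large enough, Lemma~\ref{l:pot}(b) allows $a'=a_0$. Also $\capa(\cC)\ge c2^{J/2}$ by Lemma~\ref{l:pot}(a). By Lemma~\ref{l:moment}, the probability in \eqref{eq:tail} is at most
\[
\sum_{J\ge j_0}C\exp\big\{-a'\max\{t,c2^{J/2}\}\big\}\le C(\log t)\,e^{-a't}.
\]
This proves \eqref{eq:tail} for any $a<a'$, uniformly in $u\le u_1$. For the last assertion of the theorem, take $u_1=u$ and $a_0$ close to $b^2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:LU}]
Let $\mathcal T_n$ be the event that two distinct components of $\V^u\cap B(0,2n)$ meet both $B(0,n)$ and $\partial B(0,2n)$. Outside $\mathcal T_n$, one member of every separated pair lies in a finite cluster of $\V^u$. By \eqref{eq:tail} and a union bound, it suffices to show that
\begin{equation}\label{eq:twoarms}
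\P[\mathcal T_n]\le Ce^{-a\sigma(n)}.
\end{equation}
Let $n$ be large, and choose $J$ with $\sqrt n/2<L_J\le\sqrt n$. Take as roots the $2^d$ blocks of rank $J$ that meet $\Lambda=B(0,2n)$. For $n\le k\le2n-4\sqrt n$, the set $\partial B(0,k)$ is connected, and on $\mathcal T_n$ it meets both components. By Lemma~\ref{l:cut}(b) it meets $\Sigma$. Lemma~\ref{l:pot}(a) and \eqref{eq:SigmaY} give $Y\ge c\,\sigma(n)$.

If $d=3$, then either $|\cB|\ge a_0\sigma(n)$, or $|\mathsf F|=o(n)$ and $\mathsf H$ meets $(1-o(1))n$ of the sets $\partial B(0,k)$. In both cases $Y\ge(a_0-o(1))\sigma(n)$. Now \eqref{eq:twoarms} follows from Lemma~\ref{l:moment}.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:K}]
Lemma~\ref{l:extract} with all radii zero gives $K'\subseteq K$ with $\capa(K')\ge\max\{\frac12\capa(K),c|K'|\}$. Let $j_0\le j_1<J$, and take as roots all blocks that meet $K'$ and have rank in $(j_1,J]$. Then $\|\cR\|\le2^{-j_1}|K'|$.

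Suppose that $L_{j_1}<\dist(x,\cC^u_\infty)\le L_J$ for all $x\in K'$. By Lemma~\ref{l:cut}(a), the finite set $\Sigma$ separates $K'$ from $\cC^u_\infty$, hence from infinity. Thus $\capa(K')\le\capa(\Sigma)\le CY$. We apply Lemma~\ref{l:moment}, let $J\to\infty$, and fix $j_1$ large, to get
\[
\P[\dist(K',\cC^u_\infty)>L_{j_1}]\le\exp\{2^{1-j_1}|K'|-\capa(K')/C\}\le e^{-c\,\capa(K)}.
\]
The event on the left is the intersection of the events $\{(K'+y)\cap\cC^u_\infty=\emptyset\}$ over $y\in B(0,L_{j_1})$. By the FKG inequality and translation invariance, its probability is at least $\P[K\cap\cC^u_\infty=\emptyset]^{|B(0,L_{j_1})|}$. As $j_1$ does not depend on $K$, the bound follows.
\end{proof}

\subsection{The lower bound in \eqref{eq:K}}

Let $K^v$ be the union of $K$, the clusters of $\V^v$ that meet $K$, and the neighbors of these clusters. Let $\mathsf n^v$ be the number of trajectories at level $v$ that hit $K^v$. For finite $S$, the event $\{K^v=S\}$ is determined by the trajectories that hit $S$. Therefore
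\begin{equation}\label{eq:series}
\P[K^v=S,\ \mathsf n^v=k]=\alpha_{S,k}\,v^k\,e^{-v\,\capa(S)},
\end{equation}
where $0\le\alpha_{S,k}\le\capa(S)^k/k!$ does not depend on $v$.

Take $v=2u_*$, so that $K^v$ is almost surely finite. Comparing \eqref{eq:series} at the levels $u$, $v$ and $2v$ gives
\[
\P[K\cap\cC^u_\infty=\emptyset]\ge\E\big[(u/v)^{\mathsf n^v}\big],\qquad\E\big[2^{\mathsf n^v}e^{-v\,\capa(K^v)}\big]=1.
\]
By Jensen's inequality, applied to both expectations, it suffices to prove $\E[\capa(K^v)]\le C\capa(K)$.

For $S\supseteq K$ and $y\in S\setminus K$ we have $e_S(y)\le1-h_K(y)$. Hence
\[
\capa(S)-\capa(K)=\langle e_S,1-h_K\rangle\le\sum_{y\in S}(1-h_K(y))^2 .
\]
Let $\rho_y=\dist(y,K)$. By Theorem~\ref{thm:input}(b), $\P[y\in K^v]\le Ce^{-\rho_y^c}$. By the Cauchy--Schwarz inequality along a path from $y$ to $K$, the term $(1-h_K(y))^2$ is at most $d\rho_y$ times the sum of the squared increments of $h_K$ over the edges in $B(y,\rho_y)$. After summation over $y$, each edge receives a weight of at most $C\sum_{\rho\ge1}\rho^{d+1}e^{-\rho^c}$. So $\E[\capa(K^v)]\le\capa(K)+C\cE(h_K)\le C\capa(K)$. This completes the proof of Theorem~\ref{thm:cap}.\qed

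\section{Proof of Theorem~\ref{thm:vol}}\label{sec:vol}

Here a single scale is enough. Lemmas~\ref{l:upper} and~\ref{l:lower} say that the cost of a profile for $s_L$ is its Dirichlet energy. Lemma~\ref{l:smooth} removes small sets of jumps. The theorem then follows from the properties (G1)--(G3).

Fix $0<u<u_*$ and $\kappa=4d$. Let $\eps>0$ be small, with $\eps<\min\{b/10,\sqrt u\}$ and $\sqrt{u_*}+4\eps\le1/(2\eps)$. For a large real number $N$, put
\[
L=\lfloor N^{1/(8d(2d+2))}\rfloor,\qquad R=L^{2d+2},\qquad W=B(0,N^{d+1}),
\]
so that $R^d\le N^{1/8}$. We drop $L$ from the notation of Definition~\ref{def:bad}.

\subsection{The cost of a profile}

\begin{lemma}\label{l:upper}
Let $\tau>0$. For large $N$, the following holds with probability at least $1-3e^{-\tau N^{d-2}}$. There are a function $f$ on $\Z^d$, vanishing at infinity, with $\cE(f)\le\tau N^{d-2}$, and a set $\Xi$ with $|\Xi|\le N^{d-7/4}$, such that
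\[
\text{every $x\in W\setminus\Xi$ is not bad and satisfies }\big|s(x)-|\sqrt u+f(x)|\big|\le\eps .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:upper}]
Put $t=\tau N^{d-2}$, $\delta=L^{-1/4}$ and $W'=W+D_L$, and write $[\psi]_x=\langle\mu_{x,L},\psi\rangle$. Let $\varphi$ be a centered Gaussian field on $W'$ with covariance $g$, independent of everything else. Let $\mathsf L_y$ be a sum of $\loc^u_y$ independent exponential variables of mean one. Sznitman's isomorphism theorem \cite{Sz12} states that
\begin{equation}\label{eq:iso}
\mathsf L+\tfrac12\varphi^2\quad\text{has the same law as}\quad\big(\varphi/\sqrt2+\sqrt u\big)^2 .
\end{equation}

Let $T$ be the compact set of $\psi\in\R^{W'}$ such that $|[\psi]_x|\le\delta$ and $|[\psi^2]_x-g(0,0)|\le\delta$ for all $x\in W$. Since $G\mu_{x,L}\le C/L$, both $[\varphi]_x$ and $[\varphi^2]_x^{1/2}$ are $CL^{-1/2}$-Lipschitz functions of a standard Gaussian vector. Gaussian concentration and a union bound give $\P[\varphi\in T]\to1$.

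The Cameron--Martin space of $\varphi$ consists of the functions $G\mu$ with $\mu$ supported in $W'$, and its squared norm is $\cE$. By the Gaussian isoperimetric inequality \cite{Bo}, the $r$-neighborhood in this norm of a set of probability at least $\frac12$ has probability at least $1-e^{-r^2/2}$. Take $r^2=2t$ and use \eqref{eq:iso}. With probability at least $1-e^{-t}$,
\begin{equation}\label{eq:borell}
\mathsf L+\tfrac12\varphi^2=\big(\psi/\sqrt2+\sqrt u+f\big)^2\ \text{ on $W'$, for some $\psi\in T$ and $f=G\mu$ with $\cE(f)\le t$.}
\end{equation}

A sum $\Gamma$ of $k$ independent exponential variables of mean one satisfies the Chernoff bound $\P[|\sqrt\Gamma-\sqrt k|>r]\le2e^{-r^2}$. Hence, given any value of $\loc^u$, with conditional probability at least $\frac12$,
\begin{equation}\label{eq:typical}
\varphi\in T\qquad\text{and}\qquad\big|[\mathsf L]_x^{1/2}-s(x)\big|\le\delta\ \text{ for all }x\in W.
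\end{equation}

Call $x\in W$ \emph{flat} for $f$ if $|f-f(x)|\le1/L$ on $x+D_L$. Suppose that \eqref{eq:borell} and \eqref{eq:typical} hold and that $x$ is flat. Averaging \eqref{eq:borell} over $x+D_L$ gives $[\mathsf L]_x=m^2+O(\delta(1+m))$, where $m=|\sqrt u+f(x)|$. Thus $|s(x)-m|\le C\sqrt\delta\le\eps$. The existence of $f$ as in \eqref{eq:borell} with $|s(x)-|\sqrt u+f(x)||\le\eps$ at all flat vertices is a property of $\loc^u$ alone, once the identity in \eqref{eq:borell} is dropped. If it fails and \eqref{eq:typical} holds, then \eqref{eq:borell} fails. So it fails with probability at most $2e^{-t}$.

Let $\Xi$ be the set of vertices of $W$ that are bad or not flat. A vertex that is not flat is within distance $\kappa L$ of an edge along which $f$ changes by at least $c/L^2$. There are at most $CL^{d+4}t$ such vertices. Let $k=\lceil N^{d-2}\rceil$. By Lemma~\ref{l:bad}, the probability that $W$ contains $k$ bad vertices at mutual distances larger than $2R$ is at most $(|W|e^{-L^c})^k\le e^{-t}$. If there are no such $k$ vertices, then $W$ contains at most $CR^dk$ bad vertices. In total $|\Xi|\le CN^{d-2+1/8}$.
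\end{proof}

\begin{lemma}\label{l:lower}
Let $\phi:\R^d\to(0,\infty)$ be Lipschitz and equal to $\sqrt u$ outside a compact set, and let $\rho>0$. With probability at least $\exp\{-(\cD(\phi)+o(1))N^{d-2}\}$, every $x\in B(0,\rho N)$ is not bad and satisfies $|s(x)-\phi(x/N)|\le\eps$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:lower}]
Let $E$ be the event in question and $f=\phi(\cdot/N)/\sqrt u$. By \eqref{eq:mean} and $\log z\le z-1$,
\[
\E^f[\log Z_f]\le u\sum_xf(x)\big(f(x)-\bar f(x)\big)=u\,\cE(f)=(\cD(\phi)+o(1))N^{d-2}.
\]
The relative entropy inequality says that $\P[E]\ge\P^f[E]\exp\{-(\E^f[\log Z_f]+e^{-1})/\P^f[E]\}$. So it suffices to show that $\P^f[E]\to1$.

By \eqref{eq:mean} and Lemma~\ref{l:conc}, $\P^f[|s(x)-\phi(x/N)|>\eps]\le2e^{-cL}$. Next, let $U=B(x,R)$ and $T=\sum_{y\in U}\loc^u_y$. Write $Z_f=Z'Z''$, where $Z'$ collects the factors indexed by $U$. Then $|\log Z'|\le CT/N$. Lemma~\ref{l:conc} applies to $T$ with $m,\beta\le CN^{1/8}$, and gives
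\[
\P^f[T>N]\le e^{-\sqrt N},\qquad\E[Z'']=\E^f[1/Z']\le\E^f[e^{CT/N}]\le C.
\]
Since $Z''$ depends only on the local times outside $U$, Lemma~\ref{l:bad} yields
\[
\P^f[x\text{ is bad}]\le e^{-\sqrt N}+C\,\E[Z'';\,x\text{ is bad}]\le Ce^{-L^c}.
\]
A union bound over $x$ finishes the proof.
\end{proof}

\subsection{Removing a small set of jumps}

\begin{lemma}\label{l:smooth}
Let $F=F_N$ be uniformly bounded functions on $\Z^d$ that vanish at infinity. Suppose that $\cE(F)$ is at most $\tau N^{d-2}$ after at most $N^{d-3/2}$ edges are omitted from the sum. Then there are $\widetilde F=\widetilde F_N\in\Lip$ with
\[
\cD(\widetilde F)\le\tau+o(1),\qquad\int_{\R^d}\big(\widetilde F(y)-F(\lfloor Ny\rfloor)\big)^2dy=o(1),
\]
such that $\widetilde F(y)$ is a convex combination of values of $F$ within distance $o(N)$ of $Ny$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:smooth}]
Let $m=\lceil N^{1-1/(2d)}\rceil$, and let $F'(x)$ be the mean of $F$ over $x+[0,m)^d$. Split the discrete gradient of $F$ into its parts on the retained and on the omitted edges. Averaging does not increase the $\ell^2$-norm of the first part. The second part has $\ell^1$-norm at most $CN^{d-3/2}$, so its average has $\ell^2$-norm at most $CN^{d-3/2}m^{-d/2}\le CN^{d/2-5/4}$. Hence $\cE(F')\le(\tau+o(1))N^{d-2}$.

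For $z\in[0,m)^d$, join each $x$ to $x+z$ by a translate of a fixed path with at most $dm$ steps. At most $dmN^{d-3/2}$ of these paths use an omitted edge. Applying the Cauchy--Schwarz inequality to the others, we find
\[
\sum_x(F(x+z)-F(x))^2\le C\big(mN^{d-3/2}+m^2N^{d-2}\big)=o(N^d).
\]
The same bound then holds for $\sum_x(F'(x)-F(x))^2$.

Let $F''$ be the multilinear interpolation of $F'$. By Jensen's inequality on each unit cube, $\cD(F'')\le\cE(F')$. Also $\int(F''(y)-F'(\lfloor y\rfloor))^2dy\le C\cE(F')$. Take $\widetilde F(y)=F''(Ny)$.
\end{proof}

\subsection{Upper bounds in \eqref{eq:ball} and \eqref{eq:vol}}

We work on the event of Lemma~\ref{l:upper}. Put
\[
\phi=|\sqrt u+f|,\qquad w=\max\{\sqrt{u_*}-2\eps-\phi,\,0\}.
\]
Then $w$ tends to $b-2\eps$ at infinity. If $x\in W\setminus\Xi$ is at distance exactly $L$ from a cluster of diameter larger than $4L$, then $x$ is hot by Claim~\ref{cl:irr}, and so $w(x)=0$.

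Let $S\subseteq W$ be a set such that every vertex of $\partial S$ is at distance exactly $L$ from such a cluster. Define
\begin{equation}\label{eq:reflect}
F=b-2\eps+w\quad\text{on }S,\qquad F=b-2\eps-w\quad\text{on }\Z^d\setminus S.
\end{equation}
This function is bounded by $2\sqrt{u_*}$ and vanishes at infinity. Since $w=0$ on $\partial S\setminus\Xi$, the increments of $F$ are bounded in absolute value by those of $f$ on every edge that does not touch $\Xi$. So Lemma~\ref{l:smooth} applies and provides $\widetilde F$ with $\cD(\widetilde F)\le\tau+o(1)$.

\begin{proof}[Proof of the upper bound in \eqref{eq:vol}]
Let $N=n^{1/d}$ and $\tau<I(u)$. By \eqref{eq:tail} and Lemma~\ref{l:pot}(a), $\P[N^d<\diam(\cC^u(0))<\infty]\le e^{-\tau N^{d-2}}$ for large $N$. It therefore suffices to show that, for small $\eps$ and large $N$, the event of Lemma~\ref{l:upper} excludes that $\cC=\cC^u(0)$ has $|\cC|\ge N^d$ and $\diam(\cC)\le N^d$.

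Suppose the contrary, and use \eqref{eq:reflect} with $S=\{x:\dist(x,\cC)\le L\}$. Each $y\in\cC$ is counted by $\vartheta(x)$ for every $x\in B(y,L)$, so
\begin{equation}\label{eq:count}
N^d\le|\cC|\le\sum_{x\in S}\vartheta(x).
\end{equation}
Below, $C_0$ denotes constants that do not depend on $\eps$. If $x\in S\setminus\Xi$ and $s(x)>1/\eps$, then $|f(x)|\ge1/(2\eps)$. By the discrete Sobolev inequality, there are at most $C_0\eps N^d$ such vertices. For the other $x\in S\setminus\Xi$, (G3) gives
\[
\vartheta(x)\le\Theta(\phi(x)-2\eps)+\eps\le\Theta(\sqrt{u_*}-4\eps-w(x))+\eps=\eta(F(x)+6\eps)+\eps .
\]
Outside a set of $y\in\R^d$ of measure $o(1)$, we have $|\widetilde F(y)-F(\lfloor Ny\rfloor)|\le\eps$. If moreover $\lfloor Ny\rfloor\in S$, then
\[
\widetilde F(y)\ge b/2\qquad\text{and}\qquad F(\lfloor Ny\rfloor)+6\eps\le\lambda\widetilde F(y),\quad\text{where }\lambda=1+14\eps/b.
\]
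The first inequality and the Sobolev inequality give $|S|\le C_0N^d$. So \eqref{eq:count} implies $\int\eta(\lambda\widetilde F)\ge1-C_0\eps$ for large $N$. By dilation and the definition of $I(u)$,
\[
\lambda^2(\tau+o(1))\ge\cD(\lambda\widetilde F)\ge(1-C_0\eps)^{\frac{d-2}d}I(u).
\]
This is false for small $\eps$ and large $N$.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:ball}]
Let $N=n$ and $\tau<\gamma_db^2$. By \eqref{eq:K}, we may assume that $\cC^u_\infty$ meets $B(0,N^{d+1}/2)$. Suppose that it misses $B(0,N)$ and that the event of Lemma~\ref{l:upper} occurs.

A vertex $x\in W\setminus\Xi$ at distance exactly $L$ from $\cC^u_\infty$ has $w(x)=0$, hence $|f(x)|\ge b/2$. By the Sobolev inequality, $W$ contains at most $CN^d$ vertices at distance exactly $L$ from $\cC^u_\infty$. So some $\partial B(0,k)$ with $N^{d+1}/2\le k\le N^{d+1}$ contains none. This set is connected and meets $\cC^u_\infty$, so all its vertices are closer than $L$ to $\cC^u_\infty$.

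The component $S$ of the origin in $\{x:\dist(x,\cC^u_\infty)\ge L\}$ therefore satisfies $B(0,N-L)\subseteq S\subseteq W$. Using \eqref{eq:reflect} with this $S$, we get $\widetilde F\ge b-2\eps$ on $[-1+o(1),1-o(1)]^d$. Hence $\tau+o(1)\ge\gamma_d(b-2\eps)^2$, which is false for small $\eps$ and large $N$.
\end{proof}

\subsection{Lower bounds and proof of \eqref{eq:threshold}}

The function $\theta$ is continuous on $[0,u_*)$ \cite{Te09a}, so $\eta$ is left-continuous. Replacing $F$ by $\max\{F-\delta,0\}$ and rescaling slightly, we see that the infima $I(u)$ and $\gamma_d$ may be restricted to non-negative $F$ with compact support.

For the lower bound in \eqref{eq:ball}, take such an $F$ with $F\ge1$ on $[-1,1]^d$. Apply Lemma~\ref{l:lower} with $N=n$, $\rho=1$ and $\phi=\sqrt u+(b+2\eps)\min\{F,1\}$. On its event, (G2) gives $\vartheta=0$ on $B(0,n)$, so $\cC^u_\infty$ misses $B(0,n)$. Since $\cD(\phi)\le(b+2\eps)^2\cD(F)$, this completes the proof of \eqref{eq:ball}.

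\begin{lemma}\label{l:droplet}
For $\tau>I(u)$ there is $\rho$ such that, for large $N$, the following event $E_N$ has probability at least $e^{-\tau N^{d-2}}$: some cluster of $\V^u$ with at least $N^d$ vertices lies in $B(0,\rho N)\setminus\partial B(0,\rho N)$, and $\sum_{y\in B(0,\rho N)}\loc^u_y\le N^{d+1}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:droplet}]
Choose $F\in\Lip$, non-negative and with compact support, such that $\cD(F)<\tau$ and $\int\eta(F)>1$. By the P\'olya--Szeg\H o inequality, we may take $F$ radial and non-increasing. Choose $\rho$ so that its support lies in $(-\rho/2,\rho/2)^d$. For $\eps$ small enough that $F(0)>b+8\eps$, put
\[
\phi=\max\big\{\eps,\ \sqrt{u_*}+3\eps-|F-b-3\eps|\big\},\qquad O=\{F\ge b+8\eps\}.
\]
Then $\phi=\sqrt u$ where $F=0$, and $\cD(\phi)<\tau$. We show that the event of Lemma~\ref{l:lower} implies $E_N$. On that event $s\le1/\eps$ throughout $B(0,\rho N)$. So (G1)--(G3) hold there, and the total local time is at most $CL^dN^d\le N^{d+1}$.

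On the Euclidean ball $O$ we have $\phi\le\sqrt{u_*}-2\eps$, so every $x\in NO\cap\Z^d$ is regular. By (R2), the vertices counted by $\vartheta(x)$ lie in one cluster. By (R1), this cluster is the same for neighboring $x$. Call it $\cC$. By (G3),
\[
N^{-d}|\cC|\ge N^{-d}\sum_{x\in NO\cap\Z^d}\vartheta(x)\ge\int_O\big(\Theta(\phi+2\eps)-\eps\big)-o(1).
\]
The integral tends to $\int\eta(F)>1$ as $\eps\to0$. So $|\cC|\ge N^d$ for small $\eps$ and large $N$.

Finally, let $r$ be a radius at which $F=b+3\eps$. At every vertex $x$ with $||x|_2-rN|\le1$ we have $s(x)\ge\sqrt{u_*}+\eps$. Hence $\vartheta(x)=0$ by (G2), and $x\notin\cC$. Since $\cC$ meets $B(0,L)$, it lies in the Euclidean ball of radius $rN$.
\end{proof}

By translation invariance, $\P[E_N]\le|B(0,\rho N)|\cdot\P[N^d\le|\cC^u(0)|<\infty]$. This completes the proof of \eqref{eq:vol}.

\begin{proof}[Proof of \eqref{eq:threshold}]
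As in the proof of \eqref{eq:LU},
\[
\P[\mathrm{Vol}_n\ge m]\le|B(0,n)|\cdot\P[m\le|\cC^u(0)|<\infty]+\P[\mathcal T_n].
\]
By \eqref{eq:vol} and \eqref{eq:twoarms}, this tends to $0$ if $m^{(d-2)/d}\ge(1+\delta)d\log n/I(u)$ for some fixed $\delta>0$.

Conversely, let $\tau>I(u)$ and $\delta\in(0,\frac12)$, and define $N$ by $\tau N^{d-2}=(1-2\delta)d\log n$. Let $Z$ be the number of $x\in\lceil n^\delta\rceil\Z^d\cap B(0,n/2)$ for which the translate of $E_N$ by $x$ occurs. By Lemma~\ref{l:droplet}, $\E[Z]\ge cn^{d\delta}$. By Lemma~\ref{l:two}, $\E[Z^2]\le\E[Z]+(1+o(1))\E[Z]^2$. So, with probability tending to $1$, the box $B(0,n)$ contains a finite cluster with at least $N^d$ vertices. With probability tending to $1$, it also contains a path of $\cC^u_\infty$ with at least $n/2$ vertices. These two sets are separated, so $\mathrm{Vol}_n\ge N^d$. Let $\tau\downarrow I(u)$ and $\delta\downarrow0$.
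\end{proof}

\section{Further consequences}\label{sec:further}

\subsection{Analyticity of the percolation function}

\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
We follow the scheme of \cite{PS}, with \eqref{eq:series} in place of the Cameron--Martin formula. Take $K=\{0\}$. Then $1-\theta(u)=\sum_Sp_S(u)$, where $S$ ranges over finite connected sets containing $0$ and
\[
p_S(z)=\sum_k\alpha_{S,k}\,z^ke^{-z\,\capa(S)}.
\]
Each $p_S$ is entire, and $|p_S(z)|\le e^{(|z|-\mathrm{Re}\,z)\capa(S)}p_S(|z|)$. Fix $u_1<u_*$. We have $\capa(K^u)\le1+(2d+1)\capa(\cC^u(0))$, and \eqref{eq:tail} was proved uniformly in $u\le u_1$. So there is $c_1>0$ with
\[
\sum_{S:\,\capa(S)\ge t}p_S(u)\le Ce^{-c_1t}\qquad\text{for all $u\le u_1$ and $t>0$}.
\]
By Lemma~\ref{l:pot}(a), only finitely many $S$ have $\capa(S)<t$. Hence $\sum_Sp_S$ converges uniformly on the open set $\{z:|z|<u_1,\ |z|-\mathrm{Re}\,z<c_1/2\}$, which contains $[0,u_1)$.
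\end{proof}

\subsection{Optimality of Theorem~\ref{thm:cap}}\label{sec:optimal}

By \cite[Theorem 1.1]{GRS2}, the cluster $\cC^u(0)$ is finite and contains $me_1$ with probability at least $e^{-Cm}$ if $d\ge4$, and at least $e^{-(b^2+o(1))\sigma(m)}$ if $d=3$. By Lemma~\ref{l:pot}(a), the order in \eqref{eq:tail} is therefore correct for all $d$, and
\[
\lim_{t\to\infty}\frac1t\log\P[\cC^u(0)\text{ is finite and }\capa(\cC^u(0))\ge t]=-(\sqrt{u_*}-\sqrt u)^2\qquad\text{if }d=3.
\]

Now let $m\le n/2$. By \eqref{eq:K}, $\cC^u_\infty$ meets $B(0,n/2)$ outside an event of probability $e^{-cn^{d-2}}$, which is negligible compared with the lower bounds above. So those lower bounds also apply to $\P[\mathrm{Diam}_n\ge m]$. It follows that for $\log n\ll t\le c\,\sigma(n)$, the quantity $-\log\P[\mathrm{Cap}_n\ge t]$ is of order $t$, and is asymptotic to $b^2t$ if $d=3$. In the same way, the second probability in \eqref{eq:DRS} is exponential in $n$ if $d\ge4$, and equals $\exp\{-(b^2+o(1))\frac{\pi n}{30\log n}\}$ if $d=3$. These last rates, which involve only the diameter, are the ones found in \cite{GRS1,GRS2}.

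\section{Appendix: Proofs of the lemmas on capacity}

\begin{proof}[Proof of Lemma~\ref{l:pot}]
(a) Let $A=\{x_1,\dots,x_m\}$. Summing $Ge_A=1$ over $A$ gives $\capa(A)\ge m/\max_i\sum_jg(x_i,x_j)$. By \eqref{eq:green}, the maximum is bounded if $d\ge4$, and is at most $(\frac3\pi+o(1))\log m$ if $d=3$.

(b) Otherwise there are $\delta>0$ and arbitrarily long self-avoiding paths $\gamma$ from $0$ with $P_0[\widetilde H_\gamma=\infty]\ge\delta$. By compactness there is an infinite one. By (a), its part in $\{2^k\le|x|<2^{k+1}\}$ has capacity at least $c2^k/k$. Since $\sum_k1/k=\infty$, Wiener's test \cite[Section 2.2]{La} shows that the walk almost surely visits $\gamma$ infinitely often. This is a contradiction.

(c) Take $x=0$. By \eqref{eq:green}, comparison with an integral, and Newton's formula for the potential of a Euclidean ball,
\[
G\mu_{0,L}(z)\le(1+o(1))\,c_d\min\big\{|z|_2^{2-d},\ \tfrac d2(\kappa L)^{2-d}\big\}
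\]
as $\kappa\to\infty$, uniformly in $z$ and $L$. If $|z|_2\ge\sqrt\kappa L$, then $g(y,z)\ge(1-o(1))c_d|z|_2^{2-d}$. Otherwise $g(y,z)\ge c(\sqrt\kappa L)^{2-d}$, which exceeds the displayed bound for large $\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:extract}]
Choose $J'\subseteq J$, with union $A$, to maximize $\capa(A)-c_\delta\sum_{i\in J'}(r_i+1)^{d-2}$. Comparison with the empty family gives the second inequality.

For $i\in J$, put $A'=A\cup B(x_i,r_i)$. By maximality,
\[
\cE(h_{A'}-h_A)=\capa(A')-\capa(A)\le c_\delta(r_i+1)^{d-2}.
\]
Let $\nu$ be the law of the first vertex of $\partial B(x_i,r_i)$ visited by the walk from $x_i$. Then $G\nu\le g(x_i,\cdot)$, so $\langle\nu,G\nu\rangle\le C(r_i+1)^{2-d}$. Since $h_A$ is superharmonic, the Cauchy--Schwarz inequality gives
\[
1-h_A(x_i)\le\langle\nu,h_{A'}-h_A\rangle\le\langle\nu,G\nu\rangle^{1/2}\,\cE(h_{A'}-h_A)^{1/2}\le C\sqrt{c_\delta}.
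\]
This is at most $\delta$ if $c_\delta$ is small. With $K=\{x_i:i\in J\}$, we conclude that
\[
\capa(A)\ge\langle e_A,h_K\rangle=\langle e_K,h_A\rangle\ge(1-\delta)\capa(K).\qedhere
\]
\end{proof}

\end{document}
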